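\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathsf W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\sHom}{\mathcal Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sur}{Sur}

\title{Homological vanishing for shifted discriminants: independence of class groups and Iizuka's conjecture over $\F_q[t]$}
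\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $a_1,\dots,a_k\in\F_q[t]$ be distinct. We prove that each mixed moment of the odd parts of the class groups of $\F_q[t,\sqrt{f+a_i}]$, as $f$ ranges over polynomials of large odd degree, is the product of the Cohen--Lenstra moments. The error term has a power saving, and $q$ is fixed and large in terms of the moment. It follows that the analogue of Iizuka's conjecture holds for a positive proportion of $f$. These results come from a linear vanishing range for twisted cohomology of the space of polynomials with $k$ squarefree shifts, which we prove in characteristic $p$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Ellenberg, Venkatesh and Westerland \cite{EVW16} related the Cohen--Lenstra heuristics \cite{CL84} over function fields to the homology of Hurwitz spaces, and proved that this homology stabilizes. Landesman and Levy \cite{LL24,LL25} computed the stable value. This gives each Cohen--Lenstra moment over $\F_q(t)$ once $q$ is large in terms of that moment. Later work sharpens the error term \cite{Ma26b} and weights each field by arithmetic functions of its conductor \cite{ES26}. The spaces involved are covers of configuration space, so these results treat one discriminant at a time.

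Here we consider several discriminants that are related additively, such as $f$ and $f+1$. One expects their class groups to be independent, just as Chowla's conjecture predicts independence for shifted values of the M\"obius function. The latter was proved over many fields $\F_q(t)$ by Sawin and Shusterman \cite{SS22}.

For class groups much less is known. Over $\Q$, there are explicit sparse families of simultaneous divisibility \cite{Iiz18,KP20}. There are also results on simultaneous indivisibility by $3$, deduced from the mean for a single field \cite{CS20,CW25}. Independence has been proved for $4$-ranks of multiplicatively related fields \cite{XZ26}. To our knowledge, no mixed moment of odd order has been computed for additive shifts, over $\Q$ or over any fixed $\F_q(t)$, even for two shifts and the group $\Z/3$.

\subsection{Main theorem}
Fix finite abelian groups $A_1,\dots,A_k$ of odd order. Let $q$ be a power of an odd prime $p$ dividing none of these orders. Let $n$ be odd, and let $a_1,\dots,a_k\in\F_q[t]$ be distinct and of degree less than $n$. Write $U$ for the variety of polynomials $f$ of degree $n$ such that every $f+a_i$ is squarefree. Let $C_f$ be the smooth projective curve $y^2=f(t)$, and let $Y\to U$ be the finite \'etale cover with geometric fibres $\prod_i H^1(C_{f+a_i},A_i)$.

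\begin{theorem}\label{thm:main}
There is an explicit constant $C_0$, depending only on $A_1,\dots,A_k$, with the following property. For every connected component $Y'$ of $Y_{\bar\F_q}$ and every sufficiently large prime $\ell$, the map
$$H^h(U_{\bar\F_q},\Q_\ell)\longrightarrow H^h(Y',\Q_\ell)$$
is an isomorphism for $h\le n/C_0-2$.
\end{theorem}

For $k\ge2$ the space $U$ is not a configuration space. We know of no compactification that would allow a comparison with its complex points, and we do not use one. We instead specialize to polynomials with many double roots and move these roots along the line. The stability theorems of \cite{EVW16,LL24} are not used, so the case $k=1$ gives a new proof of the moments of \cite{LL24} in odd degree.

Several ingredients have precedents. The device of gaining one degree from each of many independent blocks is used for bar complexes by Ma \cite[Theorem 1.2]{Ma26a}; our blocks are clusters of roots. Perversity of nearby cycles at infinity is used by Sawin \cite{Saw21} for sums over short intervals. The role of Lagrangian subgroups is familiar from the invariants of Weil representations \cite{NRS06}. The auxiliary points of Section \ref{sec:aux} play a part like that of the Prym representations in Putman's work on level structures \cite{Put22}.

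\subsection{Application to the Cohen--Lenstra heuristics}
Write $\Cl(f)$ for the class group of $\F_q[t,\sqrt f]$.

\begin{theorem}\label{thm:moments}
There are constants $C,\delta>0$, depending only on $A_1,\dots,A_k$, such that
$$\Bigg|\sum_{f\in U(\F_q)}\prod_{i=1}^k\#\Sur(\Cl(f+a_i),A_i)-\#U(\F_q)\prod_{i=1}^k\big|(\wedge^2A_i)[q-1]\big|\Bigg|\le C^nq^{(1-\delta)n+2}.$$
\end{theorem}

For $n\ge3$ we have $\#U(\F_q)\ge(q-1)(q-k)q^{n-1}$. So for fixed large $q$ this is an asymptotic formula with a power saving, uniformly in the shifts. The $i$-th factor of the main term is the $A_i$-moment of a single class group.

As in \cite{LL24}, a fixed $q$ gives only finitely many moments. We obtain the whole joint distribution in the iterated limit of \cite{EVW16}.

\begin{corollary}\label{cor:distribution}
Let $l$ be an odd prime and $B_1,\dots,B_k$ finite abelian $l$-groups. For each odd $q\not\equiv0,1\pmod l$, choose $k$ distinct shifts. Consider the proportion of $f\in U(\F_q)$ with $\Cl(f+a_i)[l^\infty]\cong B_i$ for all $i$. As $q\to\infty$, its upper and lower limits over odd $n\to\infty$ both tend to
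$$\prod_{i=1}^k\frac{\prod_{s\ge1}(1-l^{-s})}{|\Aut B_i|}.$$
\end{corollary}

In particular, for any $l$ and $k$ and all large such $q$, a positive proportion of $f$ have all $k$ class numbers prime to $l$.

\subsection{Application to Iizuka's conjecture}
Iizuka \cite{Iiz18} conjectured that for every prime $l$ and every $k$, there are infinitely many runs of $k$ successive quadratic fields whose class numbers are all divisible by $l$. Over function fields we obtain positive density.

\begin{corollary}\label{cor:iizuka}
Let $\nu$ be odd, let $q$ be prime to $2\nu$ and large in terms of $\nu$ and $k$, and fix distinct shifts. As $n\to\infty$ through odd integers, a positive proportion of $f\in U(\F_q)$ have the property that every $\Cl(f+a_i)$ contains an element of order $\nu$.
\end{corollary}

We do not treat real quadratic fields or small $q$.

\section{Preliminaries}

Until Section \ref{sec:arith} we work over $\bar\F_q$ and ignore Tate twists. Let $\nu$ be the exponent of $\bigoplus A_i$. Coefficients are in $\E=\bar\F_\ell$. Here $\ell>\max(n,p)$ is so large that it divides the order of none of the finite groups below.

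\subsection{Heisenberg operators}
Let $A$ be one of the $A_i$, with character group $\hat A$. On $A\oplus\hat A$ define
$$Q(a,\chi)=\chi(a),\qquad (d,d')=\frac{Q(d+d')}{Q(d)Q(d')}.$$
Since $\nu$ is odd, $d$ is isotropic exactly when $Q(d)=1$. A \emph{Lagrangian} is a subgroup equal to its orthogonal complement.

Let $V$ be a free $\Z/\nu$-module with a perfect alternating form. Pair $V\otimes\hat A$ with $V\otimes A$ by $(v\otimes\chi)(v'\otimes a)=\chi(a)^{\langle v',v\rangle}$. An element $(\mathbf u,\eta)$ of $(A\oplus\hat A)\otimes V$ acts on functions on $V\otimes A$ by
$$\W(\mathbf u,\eta)\phi(\mathbf v)=\eta(\mathbf v+\mathbf u/2)\,\phi(\mathbf v+\mathbf u).$$
These operators are natural under symplectic automorphisms of $V$, and
\begin{equation}\label{eq:heis}
\W(d\otimes v)\W(d'\otimes v')=(d,d')^{\langle v,v'\rangle/2}\,\W(d\otimes v+d'\otimes v').
\end{equation}
We say that $\phi$ has \emph{charge $b$ along $v$} if $\W(d\otimes v)\phi=(b,d)\phi$ for all $d$. For fixed $v$, the space of functions is the direct sum of its charge spaces. Let $T_v$ be the transvection $v'\mapsto v'+\langle v',v\rangle v$.

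In a symplectic basis, write $\mathbf v=\sum_\alpha (v_\alpha\otimes c_\alpha+v'_\alpha\otimes c'_\alpha)$. Let $B(\mathbf v)\subseteq A$ be the subgroup generated by the coefficients, and put $\omega(\mathbf v)=\sum_\alpha c_\alpha\wedge c'_\alpha\in\wedge^2B(\mathbf v)$. Both are symplectic invariants.

\begin{lemma}\label{lem:heis}
\emph{(a)} $T_v$ acts on vectors of charge $b$ along $v$ by $Q(b)^{-1}$.

\emph{(b)} If $N$ is Lagrangian, each character of $N\otimes V$ occurs exactly once. The invariant line is spanned by a function of $(B(\mathbf v),\omega(\mathbf v))$.
\end{lemma}
\begin{proof}
A function of charge $(a,\chi)$ is supported where $\langle\mathbf v,v\rangle=a$, and translation by $v\otimes a$ multiplies it by $\chi(a)$. This proves (a).

By \eqref{eq:heis}, the operators $\W$ permute the characters of $N\otimes V$ transitively. The number of characters is $|V\otimes A|$, so each occurs once. Now $N=\{(a,\chi):a\in B,\ \chi|_B=\psi(a\wedge\cdot)\}$ for some subgroup $B$ and character $\psi$ of $\wedge^2B$. Consider the function equal to $\psi(\omega(\mathbf v))$ on $V\otimes B$ and to zero elsewhere. One checks on the symplectic basis that it is invariant.
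\end{proof}

We put $D_i=A_i\oplus\hat A_i$ and $D=\bigoplus D_i$. A \emph{split Lagrangian} of $D$ is a sum $N=\bigoplus N_i$ of Lagrangians $N_i\subseteq D_i$.

\subsection{Sheaves on the cone over $U$}
Let $P$ be the affine space of polynomials $F$ of degree at most $n$. We count $\infty$ as a root of multiplicity $n-\deg F$. Put $X=P\times\A^1$, with coordinates $(F,\epsilon)$, and set
$$F_i=F+\epsilon^2a_i.$$
Let $j\colon X^\times\to X$ be the open set where $\epsilon\ne0$ and each $F_i$ is squarefree of degree $n$. The substitution $f=F/\epsilon^2$ identifies $X^\times$ with $U\times\mathbb G_m$, and the curve $y^2=F_i$ with $C_{f+a_i}$. We identify $P$ with the divisor $\epsilon=0$.

Let $V_i$ be the local system $H^1(C_{f+a_i},\Z/\nu)$, which we identify with first homology. Let $L$ be the local system of functions on the fibres $\prod V_i\otimes A_i$ of $Y$. For a split Lagrangian $N$, let $L^N\subseteq L$ be the invariants of $\bigoplus N_i\otimes V_i$. By Lemma \ref{lem:heis}(b) it is a constant sheaf of rank one.

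Put $K=Rj_*L$, and let $\Psi$ be the nearby cycles of $K$ along $\epsilon$. The complex $K|_P$ is the inertia cohomology of $\Psi$. So a lower bound on cohomological degrees for $\Psi$ implies the same bound for $K|_P$, also after the direct images, restrictions and summands used below.

Let $\varrho$ be the projection to $X$ from the relative smooth locus of the affine curve $y^2=F_i(t)$. Let $\cV_i$ be the part of $R^1\varrho_!\Z/\nu$ on which $y\mapsto-y$ acts by $-1$. It carries the intersection pairing and restricts to $V_i$ on $X^\times$. On $P$ all the $\cV_i$ agree, and we call this sheaf $\cV$. Its stalk at $F$ is the anti-invariant first homology of the smooth locus of $y^2=F$.

Let $\cA$ be the group algebra of $\bigoplus D_i\otimes\cV_i$, twisted as in \eqref{eq:heis}. This sheaf of algebras has semisimple stalks, and $K$ and $\Psi$ are complexes of $\cA$-modules. For a complex $G$ of $\cA$-modules on a variety $Z$ over $P$, write
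$$H_N^h(Z,G)=\Ext^h_{\E[N\otimes\cV]}(\E,G).$$
This group maps to $H^h(Z,G)$, compatibly with restriction.

\begin{lemma}\label{lem:depth}
Let $\cT$ be a smooth variety and $\cF$ a sheaf on $U\times\cT$ such that $\cF[\dim(U\times\cT)]$ is perverse. Pull $\cF$ back to $X^\times\times\cT$ and put $G=Rj_*\cF$.

\emph{(a)} If $Z\subseteq P\times\cT$ is smooth, then $G|_Z$ lies in perverse degrees $\ge\dim Z$. Hence $i^!(G|_Z)$ lies in degrees $\ge c$ for any subvariety $i\colon\Sigma\to Z$ of codimension $c$. The same holds for the nearby cycles of $G$.

\emph{(b)} If $\Lambda\subseteq P$ is a linear subspace, then $R\Gamma(X^\times\times\cT,\cF)=R\Gamma(\Lambda\times\cT,G)$.
\end{lemma}
\begin{proof}
The functor $Rj_*$ is left $t$-exact, and nearby cycles are $t$-exact \cite[4.5]{Ill94}. Restriction to a Cartier divisor lowers perverse degrees by at most one \cite[4.1.10]{BBD82}. This gives (a). For (b), $G$ is equivariant for the contracting action of $\mathbb G_m$ on $(F,\epsilon)$ with weights $(2,1)$. Both sides therefore equal $R\Gamma(\{0\}\times\cT,G)$ \cite[Lemma 6]{Bra03}.
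\end{proof}

\subsection{Clusters of roots}
Near a point $(F,0)$ with $F\ne0$, Hensel's lemma splits off from $F_i$ a monic factor $w_{x,i}$ whose roots tend to a given root $x$ of $F$. For $x=\infty$ we use the variable $1/t$. The roots of the $w_{x,i}$ form the \emph{cluster} at $x$.

Consider a product of symmetric powers of $\PP^1$ over the Witt vectors of $\bar\F_q$. Stratify it by the coincidences of its points with each other and with $0$ and $\infty$. Call a local system on an open union of strata \emph{liftable} if it is lisse over the Witt vectors. \'Etale locally, after adjoining square roots of the units in the above factorizations, all our local systems are pulled back from liftable ones.

After ordering the points, the wonderful model \cite{DCP95} has a relative normal crossings boundary. A liftable local system $\cF$ is tame along it, by Abhyankar's lemma. The usual specialization argument then applies \cite[Th.\ finitude, Appendice]{Del77}, \cite[Proposition 7.7]{EVW16}. It shows that $j_*\cF$ is lisse along the strata. It also shows that $j_*\cF$ has the same sections in characteristic $p$ as over $\C$, on any locally closed union of strata or any germ of one. Thus maps of liftable local systems along such a locus can be constructed and compared topologically.

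\begin{lemma}\label{lem:factor}
Let $\Sigma$ be the locus where prescribed groups of points coincide at distinct positions $x$, which the remaining points avoid. Along $\Sigma$, a liftable local system $\cF$ decomposes as
$$\cF\cong\bigoplus_\xi\xi\otimes\theta_\xi,\qquad\xi=\boxtimes_x\,\xi_x.$$
Here $\xi_x$ is a liftable local system for the cluster at $x$ alone. The local system $\theta_\xi$ is liftable and depends only on the positions $x$ and the remaining points. Its monodromy is given by braids that move the clusters rigidly.
\end{lemma}
\begin{proof}
Over $\C$, a tubular neighbourhood of $\Sigma$ is the product of $\Sigma$ with configuration spaces of discs. Decompose $\cF$ under the commuting braid groups of the clusters. Each constituent $\xi$ is liftable, being a summand of the tame specialization of $\cF$ to the normal cone. Put $\theta_\xi=j_*\sHom(\xi,\cF)$ on the generic part of $\Sigma$. The evaluation isomorphism extends along $\Sigma$ over $\C$, and hence in characteristic $p$.
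\end{proof}

Nearby cycles along $\epsilon$ need not be tame, but they still factor over the clusters.

\begin{lemma}\label{lem:kunneth}
Let $x$ run over $\infty$ and the multiple roots of $F$. Suppose that their multiplicities satisfy $k\sum e_x\le n$.

\emph{(a)} An \'etale neighbourhood of $(F,0)$ is smooth over a fibre product, over the $\epsilon$-line, of schemes $\mathcal M_x$ that record the clusters. The nearby cycles of $Rj_*\boxtimes\xi_x$ are the pullback of an external product $\boxtimes\Psi_x$. On the locus of $P$ where the cluster is a single root $x$, the map to $\mathcal M_x$ depends only on $x$ and the first $ke_x$ Taylor coefficients of $F$ at $x$.

\emph{(b)} Suppose that $x\ne\infty$, that $e_x=2$, that the $a_i(x)$ are distinct, and that $\xi_x$ is trivial. Then $\Psi_x$ has constant cohomology sheaves on that locus.
\end{lemma}
\begin{proof}
Let $\mathcal M_x$ parametrize $\epsilon$, monic polynomials $w_1,\dots,w_k$ of degree $e_x$, and a residue $\varphi$ modulo $\prod w_i$ with $w_i\mid\varphi+\epsilon^2a_i$. The scheme of tuples $(F,\epsilon,(w_{x,i}))$ with $w_{x,i}\mid F_i$ is \'etale over $X$ near our point. By the Chinese remainder theorem on $\PP^1$, it is locally an affine bundle over the fibre product of the $\mathcal M_x$. Part (a) now follows from smooth base change and Gabber's K\"unneth formula for nearby cycles \cite[4.7]{Ill94}.

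In (b), the locus where $F_i$ has a double root near $x$ is a divisor $\Delta_i$ that is smooth over the $\epsilon$-line. The critical values of $F_i$ and $F_{i'}$ near $x$ differ by $\epsilon^2$ times a unit. So the $\Delta_i$ are disjoint for $\epsilon\ne0$. There $Rj_*\E$ has cohomology sheaves $\E$ and $\bigoplus\E_{\Delta_i}$, whose nearby cycles are constant.
\end{proof}

This computation also shows that the irreducible discriminant hypersurfaces of the $F_i$ in $X$ are distinct.

\section{Proof of main theorem}

We will show that in low degrees all the cohomology of $L$ comes from the constant sheaves $L^N$. By Lemma \ref{lem:depth}, a class can be tested on polynomials with many triple roots. There it is detected by double roots that carry a charge. Moving these double roots kills everything except vectors fixed by a Lagrangian along loops in the degenerate curve. Finally, we show that nontrivial monodromy hidden inside the clusters contributes nothing.

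\subsection{A simple example}
Take $k=1$ and $A_1=\Z/3$. The Lagrangians are $A_1$ and $\hat A_1$. Their invariant vectors are the constant function and the indicator function of $0$.

Near a triple root there are vanishing cycles $\delta,\delta'$ with $\langle\delta,\delta'\rangle=1$, and the local monodromy takes one to the other. An invariant vector of charge zero along $\delta$ would also have charge zero along $\delta'$. This contradicts \eqref{eq:heis}. So every nonzero invariant vector has a component of some charge $b\ne0$ along $\delta$, and $Q(b)=1$ by Lemma \ref{lem:heis}(a). Thus $b$ generates one of the two Lagrangians.

Carrying the double root around a loop $\gamma$ on the curve acts on this component by $\W(b\otimes\gamma)^{\pm2}$. Unless these operators all act trivially, each such double root raises the vanishing range. The general proof follows this pattern.

\subsection{Charged double roots}
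We may assume $D\ne0$. Let $\cI$ be the set of isotropic subgroups of $D$ that are not split Lagrangians. Put
$$C_0=k\big(3|\cI|(1+50k|D|)+9\big),\quad r=\lfloor n/C_0\rfloor,\quad M=50kr,\quad m=|\cI|(r+|D|M).$$
Then $k(3m+9r)\le n$, and we may assume $r\ge2$. Choose $I_1,\dots,I_m\in\cI$ so that each member of $\cI$ occurs $r+|D|M$ times.

Let $Z$ be the smooth variety of tuples $(x_1,\dots,x_m,F)$ with $\prod(t-x_s)^2\mid F$. Here the $x_s\in\A^1$ are distinct, and are not roots of any $a_i-a_{i'}$ with $i\ne i'$. We pull $K$, $\Psi$ and $\cA$ back to $Z$. Fix one such tuple $(x_s^0)$, and let
$$\Lambda=\Big\{F:\prod(t-x_s^0)^3\mid F\Big\}\subset Z.$$
Stratify $Z$ and $\Lambda$ by the multiplicities of the roots, keeping track of the marked roots and of $\infty$. On a stratum of codimension $c$, the multiple roots and $\infty$ have total multiplicity at most $3m+2c$. If $c\le4r$, then Lemma \ref{lem:kunneth} applies and $F$ has a finite simple root. Let $\Lambda^\circ\subset\Lambda$ be the open union of the strata with $c\le4r$.

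Let $j_s\colon O_s\to Z$ be the open set where $x_s$ has multiplicity exactly two. On $O_s$, a loop around a branch of the node gives a class $\delta_s\in\cV$, well defined up to sign. It lies in the radical of the pairing, and maps to the vanishing cycle in each $V_i$. So charges $b=(b_i)\in D$ along $\delta_s$ are defined up to sign.

Let $\pi_s$ be the central idempotent of $\cA|_{O_s}$ that projects onto the charges with
$$b\notin I_s\qquad\text{and}\qquad Q(b_i)=1\ \text{ for all }i.$$
We call $s$ \emph{active} on the image of $\pi_s$, and \emph{inactive} on its kernel and outside $O_s$. Let $\cJ\subseteq\cA$ be the ideal generated by the products of more than $m-r$ distinct $\pi_s$, on the open sets where they are defined. Thus $\cJ$ is the part with fewer than $r$ inactive indices. Put
$$K'=R\sHom_\cA(\cJ,K).$$

\begin{proposition}\label{prop:triple}
At every point of $\Lambda^\circ$, the fibre of $K\to K'$ lies in degrees $\ge r$.
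\end{proposition}
\begin{proof}
Filter $\cA/\cJ$ by the number of active indices. The graded pieces are indexed by the sets $S$ of inactive indices, with $|S|\ge r$. Write $B_s=Rj_{s*}\pi_sj_s^*$. The piece of the fibre indexed by $S$ is obtained from $K$ by applying $B_s$ for $s\notin S$ and $\operatorname{fib}(\mathrm{id}\to B_s)$ for $s\in S$. We may replace $K$ by $\Psi$.

Fix a point of $\Lambda^\circ$. For each $s$, consider the group generated by the braids of the cluster at $x_s$ and by the operators $\W(d\otimes v)$, where $d\in D_i$ and $v\in V_i$ is a vanishing cycle of that cluster. These groups commute with each other and with the braids of the other clusters. So near our point $L$ is a sum of products $\boxtimes\xi_x$, in which the $s$-th group and $\pi_s$ act on the factor $\xi_{x_s}$.

The subsets $Z$ and $O_s$ are cut out factor by factor in Lemma \ref{lem:kunneth}. Hence each stalk is a sum of tensor products of complexes in degrees $\ge0$. It suffices to show that the factor at each $s\in S$ has no $H^0$.

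An element of this $H^0$ is a vector $\phi\in\xi_{x_s}$ that is fixed by the monodromy of the Milnor fibre of $\epsilon$, and is killed by $\pi_s$ at a nearby point of $O_s$. Write $\delta$ for the class $\delta_s$ at that point.

Let $v\in V_i$ be any vanishing cycle of the cluster. We claim that this monodromy contains $T_v$, acting on $V_i$ alone. The map $(F,\epsilon)\mapsto F_i$ is smooth, so all these transvections are conjugate to inertia elements along the discriminant of $F_i$. At the generic point of that hypersurface, $\epsilon\ne0$ and the other $F_{i'}$ are squarefree. This proves the claim.

By Lemma \ref{lem:heis}(a), every charge of $\phi$ along $\delta$ has $Q(b_i)=1$ for all $i$. Since $\pi_s\phi=0$, these charges lie in $I_s$. So $\phi$ is fixed by $\W(d\otimes\delta)$ for all $d\in I_s^\perp$.

The cluster has at least three roots for each $i$, so we may choose $v\in V_i$ with $\langle\delta,v\rangle=1$. Conjugating by $T_v$ shows that $\phi$ is fixed by $\W(d\otimes\delta+d_i\otimes v)$. It is therefore an eigenvector of $\W(d_i\otimes v)$. If $\phi\ne0$, then \eqref{eq:heis} gives $(d_i,d_i')=1$ for all $d,d'\in I_s^\perp$ and all $i$.

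In that case $I_s^\perp$ lies in a split Lagrangian. But $|I_s^\perp|\ge|D|^{1/2}$, with equality only if $I_s=I_s^\perp$. So $I_s$ is a split Lagrangian, which is a contradiction.
\end{proof}

\subsection{Moving the double roots}
We need two lemmas. For the first, fix a stratum of $Z$ on which $F$ has a simple root. Suppose that $M$ of the $x_s$ are exactly double roots, and let only these vary. The curve
$$C'\colon y^2=F\Big/\prod_{\text{moving}}(t-x_s)^2$$
then stays fixed. A lift of $x_s$ to $C'$ fixes the sign of $\delta_s$.

\begin{lemma}\label{lem:push}
Let $b\in D$ have $Q(b_i)=1$ for all $i$. Consider the part of $L$ with charge $b$ along each moving $\delta_s$. Moving the lift of one $x_s$ around a loop $\gamma$ in $C'$ acts on this part by $\W(b\otimes\gamma)^{\pm2}$, with a universal sign.
\end{lemma}
\begin{proof}
This is a topological statement about each $V_i$. Write $\delta=\delta_s$. The braid fixes $\delta$. It pushes the two branches of the node along $\gamma$ and its hyperelliptic conjugate. So it acts on $\delta^\perp$ by $v\mapsto v\pm2\langle v,\gamma\rangle\delta$.

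The map $(T_{\gamma+\delta}T_{\gamma-\delta}^{-1})^{\pm1}$ acts on $\delta^\perp$ in the same way. The two maps therefore differ by a power of $T_\delta$, which acts trivially by Lemma \ref{lem:heis}(a). On vectors of charge $\beta$ along $\gamma$, the same lemma gives the scalar
$$\big(Q(\beta+b_i)/Q(\beta-b_i)\big)^{\pm1}=(\beta,b_i)^{\pm2}.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:conv}
Let $\rho$ be an irreducible local system of rank two on an open set $\Omega\subseteq\A^1$. Let $\phi\colon\Omega\to J$ be a morphism to a commutative algebraic group. For $g\in J$, let $\Omega_g$ be the variety of $M$-tuples of distinct points of $\Omega$ with $\prod\phi(x_s)=g$. Then $H_c^h(\Omega_g,\rho^{\boxtimes M})=0$ for $h>3M/2$.
\end{lemma}
\begin{proof}
Define $\mu\colon J\times\Omega\to J$ by $\mu(g,x)=g\phi(x)$. It is smooth, with connected fibres of dimension one. If $G$ is a simple perverse sheaf on $J$, then so is $G\boxtimes\rho[1]$.

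By \cite[4.2.6.2]{BBD82}, ${}^pH^1R\mu_!(G\boxtimes\rho[1])$ vanishes unless $G\boxtimes\rho[1]\cong\mu^*G'[1]$ with $G'$ simple. Restricting to $J\times\{x\}$ would then make $G'$ a translate of $G^{\oplus2}$, which is impossible. So $G\mapsto R\mu_!(G\boxtimes\rho[1])$ is right $t$-exact.

Iterate this, starting from a skyscraper sheaf. We find that if the points are allowed to coincide, the cohomology of every fibre for $M'$ points lies in degrees $\le M'$.

The extension by zero of the constant sheaf from the distinct tuples has a resolution by constant sheaves on diagonals. A diagonal of codimension $c$ is placed in degree $c$ \cite{Pet17}. Consider a diagonal with $M'$ singleton blocks and $M''$ larger blocks. Fibre it over the positions of the larger blocks. It contributes in degrees at most
$$(M-M'-M'')+M'+2M''=M+M''\le3M/2.\qedhere$$
\end{proof}

\begin{proposition}\label{prop:move}
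For $h<r$, the map $\bigoplus_NH_N^h(Z,K')\to H^h(Z,K')$ is surjective. Here $N$ runs over the split Lagrangians.
\end{proposition}
\begin{proof}
\emph{Reduction to strata.} On a stalk, let $\pi_N$ be the averaging idempotent of $N\otimes\cV$. It kills every charge outside $N$. Decompose the stalk of $\cJ$ into \emph{sectors}, according to the set of active indices and their charges up to sign. Call a charge \emph{frequent} in a sector if at least $M$ active indices carry it up to sign.

By the choice of the $I_s$, for each $I\in\cI$ some frequent charge lies outside $I$. So the frequent charges generate a subgroup that is either non-isotropic or a split Lagrangian. In particular, at most one $\pi_N$ is nonzero on each sector.

It follows that the map $\cJ\to\bigoplus_N\cJ\otimes_{\E[N\otimes\cV]}\E$ is surjective. The stalks of its kernel $\mathcal Q$ are cut out of $\cJ$ by the idempotent $1-\sum\pi_N$. It suffices to show that $R\Hom_\cA(\mathcal Q,\Psi)$ lies in degrees $\ge r$.

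Filter by supports on the strata $i\colon\Sigma\to Z$. Those of codimension at least $r$ are handled by Lemma \ref{lem:depth}(a). Let $\Sigma$ have codimension $c<r$. On $\Sigma$ the sheaf $\cV$ is lisse. The contribution of $\Sigma$ is the cohomology of the summand of $i^!\Psi$ cut out by $1-\sum\pi_N$, in the sectors of $\cJ$. Fix one sector.

This summand splits into pieces, on each of which $b\otimes\cV$ has no invariants for some frequent $b$. If the frequent charges generate a split Lagrangian $N$, decompose $1-\pi_N$ into characters. Otherwise there are frequent $b,b'$ with $(b,b')\ne1$. Then $\W(b\otimes\delta_s)$ is a nontrivial scalar for any $s$ of charge $\pm b'$.

Fix one piece and its charge $b$. Let $G$ be the Verdier dual of the piece. We must show that $H_c^h(\Sigma,G)=0$ for $h>-r$. We may pass to a finite cover of $\Sigma$ on which the multiple roots are given by sections and the leading coefficient of $F$ is a square.

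\emph{The degrees of $G$.} Call $\infty$ and the multiple roots other than the active $x_s$ \emph{special}. Their total multiplicity is at most $2r+2c\le4r$. Their positions, and the first $ke_x$ Taylor coefficients of $F$ at each of them, give at most $d=8kr$ parameters.

By Lemmas \ref{lem:factor} and \ref{lem:kunneth}, $G$ is a sum of tensor products of summands of the $\theta_\xi^\vee$ with one complex for each cluster. The complexes at the special points depend only on these $d$ parameters. At an active $x_s$ the local system $\xi_{x_s}$ is trivial, by Lemma \ref{lem:heis}(a). So the complex there has constant cohomology sheaves.

Every nonzero cohomology sheaf of $G$ therefore has support of dimension at least $\dim\Sigma-d$. By Lemma \ref{lem:depth}(a), $G$ lies in perverse degrees $\le-\dim Z$. Hence $G$ lies in ordinary degrees
\begin{equation}\label{eq:degG}
\le-\dim Z-\dim\Sigma+d.
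\end{equation}

\emph{The fibres.} Choose $M$ active indices of charge $\pm b$, and call them moving. Map $\Sigma$ to a base that records all the other coordinates, together with the class of $\prod_{\text{moving}}(t-x_s)$ modulo the divisor $\sum_{\text{special}}ke_x[x]$. At $\infty$ we use $\prod(1-x_s/t)$. The base has dimension at most $\dim\Sigma-M+d$.

Each fibre is a variety $\Omega_g$ as in Lemma \ref{lem:conv}, with $J$ the group of units modulo this divisor. The $d$ parameters are constant on a fibre. So the complexes attached to the clusters have constant cohomology sheaves there.

It remains to identify $\theta_\xi$ on the fibre. Lift the moving points to $C'$. The fundamental group of their configuration space is generated by loops that move one point. Lemma \ref{lem:push} describes the action of these loops. A loop around another moving point acts trivially, since $(b,b)=1$.

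Our summand of $\theta_\xi$ is therefore a sum of local systems $\chi^{\boxtimes M}$. Here $\chi$ is an anti-invariant character of odd order of the smooth locus of $C'$. We have $\chi\ne1$, because $b\otimes\cV$ has no invariants. Pushing forward to the $t$-line turns $\chi$ into an irreducible local system of rank two.

Now apply Lemma \ref{lem:conv} and \eqref{eq:degG}. The cohomology $H_c^*(\Sigma,G)$ lies in degrees at most
$$(-\dim Z-\dim\Sigma+d)+\tfrac32M+2(\dim\Sigma-M+d)=-c+3d-\tfrac12M\le-r.\qedhere$$
\end{proof}

\subsection{Monodromy inside the clusters}\label{sec:aux}
The sheaf $\cV$ sees only loops outside the clusters. We now show that this loses nothing in low degrees.

\begin{proposition}\label{prop:aux}
For every split Lagrangian $N$ and every $h<r$, we have $H_N^h(\Lambda^\circ,K)=H^h(\Lambda^\circ,Rj_*L^N)$.
\end{proposition}

Let $\tilde X^\times\to X^\times$ be the finite \'etale cover of nontrivial characters of $\bigoplus N_i\otimes V_i$. Let $\varpi\colon\tilde X\to X$ be the normalization of $X$ in this cover. By Lemma \ref{lem:heis}(b), $L=L^N\oplus\varpi_*\mathcal L$ with $\mathcal L$ of rank one. Put $\tilde K=Rj_*\mathcal L$ and $\tilde\Lambda=\varpi^{-1}(\Lambda^\circ)$.

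At each point of $\tilde\Lambda$, the group $N\otimes\cV$ acts on $\tilde K$ through a character. Let $E\subseteq\tilde\Lambda$ be the closed set where this character is trivial. Consider $\varpi_*$ as a functor from sheaves on $\tilde\Lambda$ to $\E[N\otimes\cV]$-modules. It has an exact left adjoint, given by taking eigenspaces, which sends $\E$ to $\E_E$. Hence
$$H_N^h(\Lambda^\circ,K)=H^h(\Lambda^\circ,Rj_*L^N)\oplus H_E^h(\tilde\Lambda,\tilde K).$$
We must show that the second summand vanishes.

A point of $\tilde X^\times$ gives an $\hat N_i$-torsor on each $C_{f+a_i}$, trivialized at $\infty$. Dividing by the hyperelliptic involution gives a cover $\mathcal Y_i\to\PP^1$ with fibre $\hat N_i$. Its monodromy consists of maps $c\mapsto\pm c+c_0$, and its local monodromies are reflections. A group of such maps has a fixed point exactly when it contains no nonzero translation.

For a finite set $S\ni\infty$, define $E_S\subseteq\tilde\Lambda$ by the following condition. Each nearby cover $\mathcal Y_i$, restricted to the complement of small discs about the points of $S$, has a section. This depends only on the orbit of the covers under the local braid groups, so it makes sense in characteristic $p$.

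The set $E_S$ is closed, because roots can only enter the discs under specialization. The section is unique, because $F$ has a simple root. Simple roots in $S$ do not affect the condition. Finally, $E=\bigcup_SE_S$ and $E_S\cap E_{S'}=E_{S\cap S'}$.

\begin{lemma}\label{lem:aux}
For every finite $S\ni\infty$, the complex $R\Gamma_{E_S}(\tilde\Lambda,\tilde K)$ lies in degrees $\ge4r$.
\end{lemma}
\begin{proof}
For $0\ne b\in N_i$, the torsor defines a rank one local system $\chi_b$ on $C_{f+a_i}$. Let $\rho_b$ be its direct image on $\PP^1$. This is a summand of the permutation sheaf of $\mathcal Y_i$.

Introduce $4r$ auxiliary points of $\PP^1\setminus S$ for each pair $(i,b)$. They may coincide. Let $\cT$ be the resulting product of curves, and put
$$G=Rj_*\big(\mathcal L\otimes\boxtimes\rho_b\big)\quad\text{on }\tilde X\times\cT.$$
We bound the cohomology of $G$ on $\tilde\Lambda\times\cT$, and then on the complement of $E_S\times\cT$.

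On each component of $\tilde X^\times$, some $\chi_b$ is nontrivial on every fibre. These fibres are smooth connected curves. So the direct image along one of the corresponding auxiliary points raises the lowest degree by one. By smooth base change we may repeat this $4r$ times. Thus the cohomology of $\tilde X^\times\times\cT$ lies in degrees $\ge4r$. Since $\Lambda\setminus\Lambda^\circ$ has codimension greater than $4r$, Lemma \ref{lem:depth} gives the same bound for $R\Gamma(\tilde\Lambda\times\cT,G)$.

Next, stratify $\Lambda^\circ$ by the multiplicities of $F$ at the points of $S$ only, and let $\Sigma$ be a stratum. The set $E_S$ is open and closed in $\varpi^{-1}(\Sigma)$. Work \'etale locally on $\Sigma$, and apply Lemma \ref{lem:factor} to the clusters at $S$. Use it first away from the branch points of the $\rho_b$, and then extend across them by direct image.

Along $\Sigma\times\cT$, the part of $\varpi_*(\mathcal L\otimes\boxtimes\rho_b)$ lying off $E_S$ becomes $\bigoplus\xi\otimes\theta_\xi$. On each fibre $\cT$, the sheaf $\theta_\xi$ is a sum of external products of the sheaves $\rho_b$ of the covers outside the discs. In each product, some $\rho_b$ has monodromy containing a nontrivial translation, and so has no invariants. The direct image of $\theta_\xi$ along $\cT$ therefore lies in degrees $\ge4r$.

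This direct image commutes with $Rj_*$ and with taking supports on $\Sigma$. It also commutes with restriction to $\Lambda$. Indeed, where auxiliary points approach $S$, Lemma \ref{lem:factor} makes $\theta_\xi$ a sum of external products with Kummer sheaves in those points. So the extension to $(\PP^1)^{\dim\cT}$ commutes with base change, and proper base change applies.

Filtering by supports on the strata, we find that $R\Gamma((\tilde\Lambda\setminus E_S)\times\cT,G)$ lies in degrees $\ge4r$. Hence so does $R\Gamma_{E_S\times\cT}(G)$.

Along $E_S\times\cT$, each $\mathcal Y_i$ has its canonical section. Inclusion of this section and restriction to it give maps $\E\to\rho_b\to\E$, whose composite is $2/|N_i|$. These maps act on cohomology with supports in $E_S\times\cT$. They exhibit $R\Gamma_{E_S}(\tilde K)\otimes R\Gamma(\cT,\E)$ as a direct summand of $R\Gamma_{E_S\times\cT}(G)$. The lemma follows.
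\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:aux}]
Put $S_0=\{\infty,x_1^0,\dots,x_m^0\}$. Each point of $E$ lies in $E_S$ for a smallest set $S\supseteq S_0$. The points of $S\setminus S_0$ are multiple roots of $F$. Let $E^g$ be the locus where there are exactly $g$ of them. The unions $\bigcup_{g'\le g}E^{g'}$ are closed, so it suffices to bound each $R\Gamma_{E^g}(\tilde K)$.

If $g\ge r$, then $E^g$ has codimension at least $r$, and Lemma \ref{lem:depth}(a) applies.

Let $g<r$. The graph of $S\setminus S_0$ is closed in $E^g\times\operatorname{Sym}^g\PP^1$, and projects to $E^g$ by a universal homeomorphism. So we may push $i^!\tilde K$ forward from $E^g$ to $\operatorname{Sym}^g\PP^1$. The costalk at $S\setminus S_0$ is the cohomology with supports in
$$E_S\setminus\bigcup_{x\in S\setminus S_0}E_{S\setminus\{x\}}.$$
This is the total cofibre of the $g$-dimensional cube of complexes $R\Gamma_{E_{S'}}(\tilde K)$, with $S_0\subseteq S'\subseteq S$. By Lemma \ref{lem:aux} it lies in degrees $\ge4r-g$. The base has dimension $g$, so duality shows that $R\Gamma_{E^g}(\tilde K)$ lies in degrees $\ge4r-3g>r$.
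\end{proof}

\subsection{Finishing the proof}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $h\le r-2$ and $\alpha\in H^h(X^\times,L)=H^h(X,K)$. By Proposition \ref{prop:move}, the image of $\alpha$ in $H^h(Z,K')$ comes from $\bigoplus_NH_N^h(Z,K')$.

Restrict to $\Lambda^\circ$. By Proposition \ref{prop:triple}, the map $K\to K'$ induces isomorphisms there on $H^h$ and on each $H_N^h$. So $\alpha|_{\Lambda^\circ}$ comes from $\bigoplus_NH_N^h(\Lambda^\circ,K)$. By Proposition \ref{prop:aux}, it comes from $\bigoplus_NH^h(\Lambda^\circ,Rj_*L^N)$.

By Lemma \ref{lem:depth}, restriction from $X$ to $\Lambda^\circ$ is an isomorphism in this degree, for $L$ and for each $L^N$. So $\alpha$ comes from $\bigoplus_NH^h(X^\times,L^N)$.

The constant subsheaf $L^0=\sum_NL^N$ is a direct summand of $L$, and $X^\times=U\times\mathbb G_m$. We conclude that
$$H^h(U,L/L^0)=0\qquad\text{for }h\le r-2.$$
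The case $h=0$ shows that $L^0$ consists of all functions that are constant on the components of $Y$. The theorem follows with coefficients in $\E$. Since $\ell$ does not divide the degrees of the components, it follows with coefficients in $\Q_\ell$ by Nakayama's lemma.
\end{proof}

\section{Proof of arithmetic statements}\label{sec:arith}

\subsection{Mixed moments}
\begin{proof}[Proof of Theorem \ref{thm:moments}]
Since $n$ is odd, $\Cl(f)$ is the group of rational points of the Jacobian of $C_f$. So the fibre of $Y$ over $f\in U(\F_q)$ has $\prod_i\#\Hom(\Cl(f+a_i),A_i)$ rational points. By M\"obius inversion over subgroups, it suffices to estimate
$$\#Y(\F_q)-\#U(\F_q)\prod_i\sum_{B\subseteq A_i}\big|(\wedge^2B)[q-1]\big|.$$
For $n<2C_0$ the trivial bound suffices, provided $\delta\le1/(2C_0)$. So assume $n\ge2C_0$.

We saw that every locally constant function on $Y_{\bar\F_q}$ lies in $L^0$. By Lemma \ref{lem:heis}(b), it is a function of the invariants $(B_i,\omega_i)_i$. These invariants are locally constant. All their values occur, because the genus exceeds $\operatorname{rk}A_i+\binom{\operatorname{rk}A_i}{2}$. So they index the geometric components of $Y$.

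Frobenius fixes $B_i$ and multiplies $\omega_i$ by $q^{\pm1}$. The main term is therefore $\#Y_0(\F_q)$, where $Y_0=U\times\pi_0(Y)$.

Apply Theorem \ref{thm:main}, Poincar\'e duality and Deligne's bound \cite{Del80}. For all $s\ge1$ we obtain
$$\#Y(\F_{q^s})-\#Y_0(\F_{q^s})=\sum_\alpha c_\alpha\alpha^s,\qquad|\alpha|\le q^{n+2-n/(2C_0)},$$
with distinct $\alpha$ and nonzero integers $c_\alpha$. It remains to show that $\sum|c_\alpha|\le C^n$. These integers are determined by the point counts. So we may replace $Y$ by any scheme with the same point counts.

Write each $A_i$ as a sum of cyclic groups. We are then counting tuples of ideal classes killed by given odd integers $e$. Let $f$ be squarefree of degree $n$. Each ideal class of $\F_{q^s}[t,\sqrt f]$ has a unique representative $(u,y-v)$ with
$$u\text{ monic},\qquad\deg v<\deg u<n/2,\qquad u\mid f-v^2.$$
The class is killed by $e$ exactly when some function with pole order $e\deg u$ at infinity divides all the products $u^a(y-v)^{e-a}$. This function is unique if we normalize its leading coefficient, and the quotients are then unique too. Squarefreeness is expressed by the unique reduced B\'ezout identity between $f$ and $f'$. We also adjoin the inverse of the leading coefficient of $f$.

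Thus $Y$ has the same point counts as a disjoint union of $n^{O(1)}$ affine schemes. Each is defined by $O(n)$ equations of bounded degree in $O(n)$ variables. The same is true of $U$. For $R$ equations of degree at most $d$ in $R'$ variables, the sum of the compactly supported Betti numbers is at most $3(d+2)^{R+R'}$ \cite[Theorem 12]{Kat01}. This gives $\sum|c_\alpha|\le C^n$.
\end{proof}

\subsection{Distribution and divisibility}
\begin{proof}[Proof of Corollary \ref{cor:distribution}]
Suppose that the statement fails. Choose a sequence $q\to\infty$ along which it fails, and let $n$ grow so fast that the proportions stay away from the stated value. Since $l\nmid q-1$, Theorem \ref{thm:moments} shows that each mixed moment for $l$-groups tends to $1$.

These are the mixed moments of $k$ independent groups with the Cohen--Lenstra distribution. By \cite[Theorem 1.3]{Lee22}, convergence of all mixed moments to $1$ implies convergence of the joint distribution after tensoring with $\Z/l^a$, for every $a$. Taking $l^a$ larger than the exponents of the $B_i$ gives a contradiction.
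\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iizuka}]
Put $\sigma(f)=\prod_i\#\Sur(\Cl(f+a_i),\Z/\nu)$. By Theorem \ref{thm:moments}, the mean of $\sigma$ tends to $1$. Also
$$\sigma(f)^2\le\prod_i\#\Hom\big(\Cl(f+a_i),(\Z/\nu)^2\big),$$
and the same theorem shows that the right side has bounded mean. By the Cauchy--Schwarz inequality, $\sigma(f)\ne0$ for a positive proportion of $f$.
\end{proof}

\end{document}
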